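# Threshold dynamics and continuation beyond type II blow-up for the energy-critical NLS equation in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study radial solutions of the focusing quintic Schrödinger equation in $\mathbb R^3$ that stay close to the family of ground states, for data in a weighted neighbourhood of truncated ground states. Such data form a Lipschitz hypersurface. On an open dense subset of it the solution is global and concentrates a ground state at a scale asymptotic to a multiple of $1/t$. Finite-time type II blow-up is therefore exceptional even at the threshold. When it occurs, the solution has a canonical continuation, which is the limit of all nearby global threshold solutions. The bubble reappears at once, and neither mass, energy nor phase is lost. We also exhibit blow-up solutions that are unstable by an abrupt rotation of the phase.

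## I. INTRODUCTION

This paper concerns radial solutions of
$$iu_t+\Delta u+|u|^4u=0,\qquad x\in\mathbb R^3 .\tag{1.1}$$
We determine how a typical solution near the ground state behaves, and what becomes of the exceptional ones after they blow up.

Equation (1.1) is locally well posed in $\dot H^1$ [6]. It preserves $H^2$ regularity and conserves the mass and the energy $E(u)=\int\frac12|\nabla u|^2-\frac16|u|^6$. We label the radial ground states by one complex number $q\ne0$:
$$Q_q=\frac{q}{\sqrt{r^2+\lambda^2}},\qquad \lambda=\frac{|q|^2}{\sqrt3},\qquad r=|x| .$$
The usual ground state is $W=Q_{\sqrt3}$. Since $Q_q$ is the Coulomb profile $q/r$ smoothed at scale $\lambda$, we call $q$ the *charge*, as in the theory of point interactions [2].

The radial dynamics with $E\le E(W)$ was classified in [9,14]. For slightly larger energy, Nakanishi and Roy [21] proved that a finite-mass solution scatters, blows up in finite time, or stays near the ground states during its whole lifespan. They left open the dynamics in the last case, which has since been explored through special solutions:

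- Ortoleva and Perelman [22] constructed global solutions with $\lambda\sim t^{-\nu}$, $|\nu|$ small.
- Schmid [24] constructed type II (that is, $\dot H^1$-bounded) blow-up with $\lambda\sim(T-t)^{1/2+\nu}$, $\nu>1$.
- T. Kim [16] constructed smooth solutions with $\lambda\sim(T-t)^{2L}$, of formal codimension $2L$.

These constructions do not say which behaviour is typical, or whether a solution can be continued past the singularity.

To state the results we need coordinates. A radial function near the ground states is uniquely written as $u=Q_q+\varphi$, with one complex orthogonality condition on $\varphi$ (Section II B). Put
$$w_\lambda=\frac r{\sqrt{r^2+\lambda^2}},\qquad z=ru_r+w_\lambda^2u=r\varphi_r+w_\lambda^2\varphi .$$
Write $\|\cdot\|$ for the norm of $L^2((0,\infty),dr)$, so that $\|z\|\simeq\|\nabla\varphi\|_{L^2(\mathbb R^3)}$. Let $\mathcal T$ be the tube $\|z\|<\delta_0$, where $\delta_0$ is a small absolute constant. A solution, or its datum, is *trapped* if $u(t)\in\mathcal T$ on the whole forward lifespan $[0,T)$. Define
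$$\Sigma=\{u\in H^2_{\rm rad}(\mathbb R^3):|x|^2\nabla u\in L^2\},\qquad \|z\|_{[s]}=\|z\|_{\dot H^s}+\|\langle r\rangle z\|_{L^1(dr)},$$
where $\dot H^s$ on the half-line is defined by the sine transform. Throughout,
$$\sigma=\tfrac25,\qquad\sigma'=\sigma-\tfrac12=-\tfrac1{10}.$$
The data belong to the open subset
$$\mathcal O_\varepsilon=\{u\in\Sigma\cap\mathcal T:\|z\|_{[\sigma]}<\varepsilon\}$$
of $\Sigma$. If $\chi$ is a radial cutoff equal to $1$ near the origin, then $\chi Q_q\in\mathcal O_\varepsilon$ for small $q$. Up to symmetries, these functions are $W$ cut off at a large radius. We fix $\varepsilon$ small and let $\mathcal M$ be the set of trapped data in $\mathcal O_\varepsilon$. By [21], the remaining data in $\mathcal O_\varepsilon$ scatter or blow up in finite time.

**Theorem 1 (Generic threshold behaviour).** *$\mathcal M$ is a nonempty Lipschitz hypersurface of $\mathcal O_\varepsilon$. Let $\mathcal M_*$ be the set of $u_0\in\mathcal M$ for which $T=\infty$ and*
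$$\sqrt t\,q(t)\to c\ne0,\qquad \|u(t)-Q_{q(t)}-e^{it\Delta}u_+\|_{\dot H^1}\to0\tag{1.2}$$
*for some $c$ and $u_+$. Then $\mathcal M_*$ is open and dense in $\mathcal M$. More precisely, through every point of $\mathcal M$ passes a two-dimensional Lipschitz disc in $\mathcal M$ that meets $\mathcal M\setminus\mathcal M_*$ in a set of Hausdorff dimension at most $3/2$.*

Thus the typical threshold solution blows up at infinite time, with $\lambda\sim|c|^2/(\sqrt3\,t)$ and a convergent phase. The same rate is known for the critical heat equation [8]. Invariant hypersurfaces of this kind were constructed in [23] for the cubic NLS and in [18] for the critical wave equation.

**Theorem 2 (Continuation).** *For each $u_0\in\mathcal M$ there is $u\in C([0,\infty);L^2)\cap L^\infty H^1$ such that every sequence of global solutions with data in $\mathcal M$ tending to $u_0$ converges to $u$ in $L^2$, locally uniformly in time. The charges converge uniformly to a continuous function $q$, and $z^n\to z$ in $L^2(dr)$ uniformly in time. Moreover:*

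*(a) $u$ solves (1.1) in the sense of distributions, conserves mass, and agrees with the maximal solution on $[0,T)$.*

*(b) The singular set $\mathcal S=\{t:q(t)=0\}$ is closed and has empty interior. Outside $\mathcal S$, $u$ is a strong $\dot H^1$ solution with energy $E(u_0)$. For $t\in\mathcal S$, $E(u(t))=E(u_0)-E(W)$.*

*(c) Any two such continuations satisfy*
$$\sup_{t\ge0}\Big[(1+t)^{1/2}|q-\tilde q|+\|z-\tilde z\|_{\dot H^{\sigma'}}\Big]\lesssim\|z(0)-\tilde z(0)\|_{[\sigma']}.\tag{1.3}$$

This contrasts with the mass-critical NLS, where limits of nearby solutions lose the phase at the singularity [10,19].

**Theorem 3 (Rotational instability).** *There is a Schwartz datum $u_0\in\mathcal M$ whose solution blows up in finite time, with the following properties. The set $\mathcal S$ is compact. There are two sequences of Schwartz data in $\mathcal M_*$, both tending to $u_0$, for which the total increments of $\arg q$ on $[0,\infty)$ differ by at least $2\pi-o(1)$.*

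By (1.3), this discrepancy arises in arbitrarily small neighbourhoods of $\mathcal S$. Instability by rotation was discussed for Schrödinger maps in [20], and exhibited for the Chern–Simons–Schrödinger equation in [15].

The results are restricted to radial data in $\mathcal O_\varepsilon$ and their rescalings. We do not claim that the particular solutions of [16,24] lie in this class, and we do not compute blow-up rates.

The mechanism is as follows. Seen from outside, a small bubble is a resonant point interaction, that is, a Neumann condition for $ru$ at $r=0$. Hence $q$ is nearly the boundary value of a free Neumann wave. Such a complex curve typically misses the origin and decays like $t^{-1/2}$. If it hits the origin, it simply goes on. The difficulty is to prove estimates that are uniform as $\lambda\to0$, even for the difference of two solutions whose scales are not comparable.

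Several tools are borrowed. The variable $z$ comes from the factorization of $L_-$ used in [5,17]. A derivative variable with a moving scale was used for Schrödinger maps in [11]. Kato smoothing [13] was applied to the linearization at $W$ in [16]. Describing a point interaction by an integral equation for its charge follows [1], and the decay bootstrap is the method of majorants of [3].

Section II introduces the coordinates and the free estimates. Section III derives the modulation equations, and Section IV treats the linearized problem. Section V proves decay and Lipschitz bounds. Theorem 1 is proved in Section VI, and Theorems 2 and 3 in Section VII. Two appendices contain an ODE lemma and a unique continuation lemma.

## II. PRELIMINARIES

### A. Linearization around the ground state

We work with $v=ru$ on the half-line. The unit scale $\lambda=1$ corresponds to $q_*=3^{1/4}$, and there we omit subscripts. Put
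$$P=\frac3{(1+r^2)^2},\quad L_-=-\partial_r^2-P,\quad L_+=-\partial_r^2-5P,\quad \mathcal L\psi=L_-\operatorname{Im}\psi-iL_+\operatorname{Re}\psi .$$
The solutions of $\mathcal L\psi=0$ that vanish at $0$ are the real combinations of $iw$ and $\tilde w=w\,\frac{r^2-1}{r^2+1}$. The operator $\mathcal L$ is skew-symmetric for $\Omega(f,g)=\operatorname{Im}\int f\bar g\,dr$.

We use the following facts from [9, §5] and [21, §§2–3]. The only nonzero real eigenvalues of $\mathcal L$ are $\pm\kappa$, and they are simple. The eigenfunctions are $e_\pm=r\mathcal Y_\pm$, with $\mathcal Y_\pm$ radial Schwartz functions, and $\Omega(e_+,e_-)\ne0$.

With $A_\lambda=w_\lambda\partial_rw_\lambda^{-1}$ we have $z=A_\lambda v$, and
$$A^*A=L_-,\qquad AA^*=-\partial_r^2+U,\qquad U=\frac{2+3r^2}{r^2(1+r^2)^2}.$$
For $q=|q|e^{i\theta}$ we set $S_qf=e^{i\theta}\lambda^{-1/2}f(\cdot/\lambda)$. We also put $\mathsf e=Ae_+$ and $\mathcal Y_q=S_q\mathcal Y_+$.

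### B. Coordinates

Choose a real $\rho\in C_c^\infty((1,2))$ such that the functional $\ell(f)=\int\rho f/w$ satisfies
$$\ell(w)=1,\qquad\ell(\tilde w)\neq0,\qquad\ell(e_+)=0 .$$
This is possible because the functions involved are analytic, and $e_+$ decays while $w$ and $\tilde w$ do not. Let $\ell_\lambda(f)=\ell(f(\lambda\,\cdot))$ and $\psi=r\varphi$.

The orthogonality condition is $\ell_\lambda(\psi)=0$, that is, $q=\ell_\lambda(v)$. By [21, §3], it determines $q$ uniquely near the ground states, and a solution in $\mathcal T$ exists for a further time $\gtrsim\lambda^2$. Adding $a\mathcal Y_q$ to $u$, with $a$ real, leaves $q$ unchanged and adds $aS_q\mathsf e$ to $z$.

With $H(r)=\int_0^{r/\lambda}\rho$, we recover $\psi$ from $z$ by
$$\psi=B_\lambda z:=w_\lambda\Big(\int_0^r\frac{Hz}{w_\lambda}-\int_r^\infty\frac{(1-H)z}{w_\lambda}\Big).\tag{2.1}$$
We also define
$$y=-\int_r^\infty z,\qquad p=y(0),\qquad m(z)=\sup_r|y|,\qquad \mathsf z=|z|+w_\lambda|\varphi| .$$

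**Lemma II.1.** *For $0\le a<3/2$ and $b\in\{0,1\}$,*
$$|\varphi|\lesssim\min\big(r^{-1/2}\|z\|,\ r^{\sigma-1/2}\|r^{-\sigma}z\|,\ r^{-1}m(z)\big),\qquad|\partial_qB_\lambda z|\lesssim\|z\|,\tag{2.2}$$
$$\|r^{-a}\langle r/\lambda\rangle^{-b}\mathsf z\|\lesssim\|r^{-a}\langle r/\lambda\rangle^{-b}z\|,\qquad \|\psi_r-z\|\lesssim\lambda^\sigma\|r^{-\sigma}z\| .\tag{2.3}$$
*The first bound in (2.3) also holds with $\lambda\partial_\lambda\varphi$ in place of $\varphi$.*

*Proof.* By scaling, take $\lambda=1$. By (2.1), $|\varphi|+|\partial_\lambda\varphi|$ is at most $C\int_r^2|z|\,dr'/r'$ for $r\le1$, and at most $Cr^{-1}\int_1^{2r}|z|$ for $r\ge1$. The Cauchy–Schwarz and Hardy inequalities give the first two bounds on $\varphi$ and the first part of (2.3). Integrating by parts in (2.1) gives the bound by $m(z)$. For $\partial_qB_\lambda z$, use in addition $\partial_\lambda w=O(r^{-2})$ at infinity. Finally, $\psi_r-z=(1-w^2)\varphi$. ∎

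If $u\in H^1\cap\mathcal T$, then $v$ vanishes at infinity, so
$$v=-w_\lambda\int_r^\infty\frac z{w_\lambda}=y+w_\lambda\int_r^\infty y\,\partial_r(w_\lambda^{-1}).\tag{2.4}$$
Applying $\ell_\lambda$ gives
$$q=p+J_\lambda(z),\qquad J_\lambda(z)=\int_0^\infty\Big(1-\frac H{w_\lambda}\Big)z\,dr .\tag{2.5}$$
At unit scale the kernel is smooth, has bounded variation, and is $O(r^{-2})$ at infinity. Hence
$$|J_\lambda(z)|\lesssim\min\big(m(z),\ |q|\|z\|,\ |q|^{1+2\sigma}\|r^{-\sigma}z\|\big),\qquad|\partial_qJ_\lambda(z)|\lesssim\|z\| .$$
Therefore, in $H^1\cap\mathcal T$,
$$|q|\simeq|p|,\qquad|q-\tilde q|\lesssim m(z-\tilde z),\qquad|q-p|\lesssim|q|^{1+2\sigma}\|r^{-\sigma}z\| .\tag{2.6}$$

Conversely, given $z$ small in $L^2$ with $p\ne0$, we can solve (2.5) for $q$ by contraction and recover $v$ from (2.4). By Hardy's inequality, $u\mapsto z$ is thus a locally bi-Lipschitz bijection from $\Sigma\cap\mathcal T$ onto
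$$\{z\in H^1_0(0,\infty):r^2z\in L^2,\ \|z\|<\delta_0,\ p\ne0\}.$$

### C. The free evolution

Let $e^{it\partial^2}$ be the Dirichlet group on the half-line, and let $\Gamma F=\int_0^te^{i(t-t')\partial^2}F(t')dt'$. Set
$$\|z\|_{X_s}=\|r^{-1-s}z\|,\qquad\|F\|_{Y_s}=\|r^{1-s}F\| .$$
We use three values of $s$. For $s=\sigma,\sigma'$ put $\alpha=1/6$. For $s=0$ put $\alpha=0$, and let $\|f\|_{[0]}$ mean $\|f\|$. The space $\mathbf X_s$ has norm $\|(1+t)^\alpha z\|_{L^2_tX_s}$, and $\mathbf Y_s$ is defined likewise. Note that $\|f\|+\|f\|_{[\sigma']}\lesssim\|f\|_{[\sigma]}$, and that $\|r^{-\sigma}f\|\lesssim\|f\|_{\dot H^\sigma}$ by Hardy's inequality.

For $j=0,1$ and $\operatorname{Im}k\ge0$, the kernel of $(-\partial_r^2+2j/r^2-k^2)^{-1}$ is a spherical component of the free resolvent in $\mathbb R^3$:
$$G_j=\frac12\int_{|r-r'|}^{r+r'}e^{ikd}\Big(\frac{r^2+r'^2-d^2}{2rr'}\Big)^j\mathrm dd,\qquad|G_j|\le\min\Big(r,r',\frac2{|k|}\Big).\tag{2.7}$$
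The last bound follows by integration by parts. By Schur's test for homogeneous kernels, $\min(r,r')$ maps $Y_s$ to $X_s$ when $|s|<1/2$.

**Lemma II.2.** *$\Gamma$ maps $L^2_tY_s$ to $L^2_tX_s$, and*
$$\|e^{it\partial^2}f+\Gamma F\|_{\mathbf X_s\cap L^\infty_t\dot H^s}\lesssim\|f\|_{[s]}+\|F\|_{\mathbf Y_s}.$$

*Proof.* The first claim follows, for all $|s|<1/2$, from (2.7) and Plancherel's theorem in $t$. The pseudoconformal change of variables $(t,r)\mapsto(-(1+t)^{-1},r/(1+t))$ turns it into the same estimate with the weight $(1+t)^s$ on both sides. Interpolation with change of measure [25] then allows the weight $(1+t)^\alpha$ whenever $|\alpha|+|s-\alpha|<1/2$. Our three pairs satisfy this condition.

Next, Plancherel's theorem and $\int r^{-2-2s}\sin^2(kr)\,dr=C_sk^{1+2s}$ give $\|e^{it\partial^2}f\|_{L^2_tX_s}\lesssim\|f\|_{\dot H^s}$. The dual of this estimate, with $-s$ in place of $s$, gives the $\dot H^s$ bound for $\Gamma F$.

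Finally, the Dirichlet kernel is $O(\min(t^{-1/2},rr't^{-3/2}))$. Hence $\|e^{it\partial^2}f\|_{X_s}\lesssim t^{-1-s}\|\langle r\rangle f\|_{L^1}$ for $t\ge1$, which accommodates the time weight. ∎

## III. MODULATION EQUATIONS

Let $u$ be an $H^2$ solution in $\mathcal T$. By symmetry we may compute at an instant when $q=q_*$. Then $v_t=\mathcal L\psi+irn$, where $n$ is the part of $|Q+\varphi|^4(Q+\varphi)$ of degree at least two in $\varphi$.

Differentiating $q=\ell_\lambda(v)$ gives
$$\dot q+\dot\lambda\big[q_*\ell(\partial_\lambda w)-(\partial_\lambda\ell)(\psi)\big]=\ell(\mathcal L\psi+irn).$$
Here $\dot\lambda=2\operatorname{Re}\dot q/q_*$ and $\tilde w=w+2\partial_\lambda w$. The real part therefore yields $\dot\lambda=\omega(z)$, where $\omega$ is a smooth function of $z\in L^2(1,2)$ that vanishes at $0$. Its linear part is
$$\omega_0(z)=\frac{2\operatorname{Re}\ell(\mathcal L\psi)}{q_*\ell(\tilde w)} .$$
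For general $q$ we obtain
$$\lambda^2|\dot q|\lesssim|q|\,\|z\|_{L^2(\lambda,2\lambda)}.\tag{3.1}$$

Differentiating $z=A_\lambda v$, and using $\partial_\lambda A=-2r(1+r^2)^{-2}$, gives
$$z_t=iz_{rr}+\mathcal F(q,z),\qquad\mathcal F(q,z)=\lambda^{-2}S_q\mathcal F(q_*,S_q^{-1}z),\tag{3.2}$$
$$\mathcal F(q_*,z)=-iUz+4iP\operatorname{Re}z+4iP'\operatorname{Re}\psi+iA(rn)-\frac{2r\,\omega(z)}{(1+r^2)^2}(q_*w+\psi).$$
Write $\mathcal F(q,z)=\mathcal V_qz+\mathcal E_q(z)$, where $\mathcal V_q$ is the real-linear part in $z$.

The solution satisfies $z\in C_tH^1_0$, so (3.2) holds in $H^{-1}$ and Duhamel's formula applies. Also $z\in L^2_{\rm loc}([0,T);X_s)$ for our three values of $s$. This follows from Hardy's inequality and the local smoothing effect $u\in L^2_{\rm loc}H^{5/2}_{\rm loc}$ [7].

**Lemma III.1.** *Let $\|z\|,\|\tilde z\|\le\delta\le\delta_0$ and $\Lambda^{1/2}\ge\max(|q|,|\tilde q|,m(z),m(\tilde z))$. Then*
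$$\|\langle r/\lambda\rangle\mathcal V_qz\|_{Y_s}+|q|\,\|\langle r/\lambda\rangle\partial_q\mathcal V_qz\|_{Y_s}\lesssim\|\langle r/\lambda\rangle^{-1}z\|_{X_s},\tag{3.3}$$
$$\|\langle r/\Lambda\rangle^{1/2}\mathcal E_q(z)\|_{Y_s}\lesssim\delta\|z\|_{X_s},\tag{3.4}$$
$$\begin{aligned}&\big\|\langle r/\Lambda\rangle^{1/2}\big[\mathcal F(q,z)-\mathcal F(\tilde q,\tilde z)-\mathcal V_q(z-\tilde z)\big]\big\|_{Y_{\sigma'}}\\&\qquad\lesssim\delta\|z-\tilde z\|_{X_{\sigma'}}+\big(|q-\tilde q|+m(z-\tilde z)\big)\big(\|z\|_{X_\sigma}+\|\tilde z\|_{X_\sigma}\big).\end{aligned}\tag{3.5}$$

*Proof.* The estimates are scale invariant, so take $q=q_*$. We have
$$|\mathcal Vz|\lesssim r^{-2}\langle r\rangle^{-2}\mathsf z+r^2\langle r\rangle^{-5}\|z\|_{L^2(1,2)} .$$
The derivative $\partial_q\mathcal Vz$ obeys the same bound once $w|\partial_\lambda\varphi|$ is added to $\mathsf z$. Lemma II.1 gives (3.3).

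Next, $A(rn)=rn_r+w^2n$, while $r\varphi_r=z-w^2\varphi$ and $rQ_r=-w^2Q$. Up to complex conjugations, $A(rn)$ is thus a sum of terms of the form
$$(\text{quartic monomial in }Q,\varphi\text{ containing }\varphi)\times(z\text{ or }w^2\varphi).\tag{3.6}$$
Hence
$$|\mathcal E(z)|\lesssim(|Q|+|\varphi|)^3|\varphi|\,\mathsf z+\delta\|z\|_{L^2(1,2)}\,r\langle r\rangle^{-7/2}.\tag{3.7}$$
By (2.2), $|Q|+|\varphi|\lesssim\Xi:=r^{-1/2}\langle r/\Lambda\rangle^{-1/2}$ and $|\varphi|\lesssim\delta r^{-1/2}$. This proves (3.4).

For (3.5), first vary $z$ at fixed $q$ and telescope (3.6). If the difference falls on the last factor, we argue as for (3.4). Otherwise we use $|\varphi-\tilde\varphi|\lesssim m(z-\tilde z)/r$, together with
$$\|\langle r/\Lambda\rangle^{1/2}r^{-1}\Xi^3\mathsf z\|_{Y_{\sigma'}}\le\|r^{-3/2-\sigma'}\mathsf z\|\lesssim\|z\|_{X_\sigma}.\tag{3.8}$$
The terms containing $\omega$ contribute at most
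$$\big(\delta\|z-\tilde z\|_{L^2(1,2)}+m(z-\tilde z)\|\tilde z\|_{L^2(1,2)}\big)\,r\langle r\rangle^{-7/2},$$
and $r\langle r\rangle^{-3}\in Y_{\sigma'}$.

It remains to vary $q$. We claim that
$$\|\langle r/\Lambda\rangle^{1/2}\partial_q\mathcal F(q,z)\|_{Y_{\sigma'}}\lesssim\|z\|_{X_\sigma}.\tag{3.9}$$
This is again scale invariant. For $\mathcal V$ it follows from (3.3) with $s=\sigma$. In (3.6) we have $|\partial_qQ|+|\partial_q\varphi|\lesssim1/r$ and $|\partial_qw^2|\lesssim w^2\langle r\rangle^{-2}$. Since each term carrying $w^2$ contains two factors $\varphi$, the derivative is $O(r^{-1}\Xi^3\mathsf z)$, and (3.8) applies. The derivative of the terms containing $\omega$ is $O(\|z\|_{L^2(1,2)}r\langle r\rangle^{-7/2})$.

Now integrate (3.9) along a path from $q$ to $\tilde q$ of length $\lesssim|q-\tilde q|$ in the punctured disc of radius $\Lambda^{1/2}$. ∎

No relation between $|q|$ and $|\tilde q|$ is required in (3.5). This is what will let us pass through $q=0$.

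## IV. SPECTRAL AND DISPERSIVE PROPERTIES OF THE LINEARIZATION

### A. The resolvent at fixed scale

Put $\mathcal G=i\partial_r^2+\mathcal V$. For $\psi=Bz$,
$$\mathcal Gz=A\Big(\mathcal L\psi-\frac{\operatorname{Re}\ell(\mathcal L\psi)}{\ell(\tilde w)}\tilde w\Big),\qquad B\mathcal Gz\in\mathcal L\psi+\operatorname{span}_{\mathbb R}(iw,\tilde w).\tag{4.1}$$
The coefficient of the unstable mode is
$$\beta(z)=\frac{\Omega(Bz,e_-)}{\Omega(e_+,e_-)},\qquad\beta_q=\beta\circ S_q^{-1}.$$
By (2.1), $\beta$ is integration against a smooth, rapidly decaying function that is $O(r^2)$ at the origin. In particular, $|\beta_q(f)|\lesssim\lambda^s\|f\|_{\dot H^s}$.

The kernel of $\mathcal L$ is $\Omega$-orthogonal to $e_-$, so $\beta(\mathsf e)=1$ and $\beta(\mathcal Gz)=\kappa\beta(z)$. Cutoffs extend the last identity from test functions to the elements of $X_s$ used below. We remove the instability by setting
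$$\mathcal V^\sharp z=\mathcal Vz-2\kappa\beta(z)\mathsf e,\qquad\mathcal G^\sharp=i\partial_r^2+\mathcal V^\sharp .$$
The rescaled operator $\mathcal V_q^\sharp$ also satisfies (3.3). For the rest of this subsection, real-linear operators are complexified and act on $\mathbb C^2$-valued functions.

**Theorem IV.1.** *For $\operatorname{Re}\zeta>0$ and $F\in Y_s$, the equation $(\zeta-\mathcal G^\sharp)z=F$ has a unique distributional solution $z\in X_s$. It satisfies $\|z\|_{X_s}\lesssim\|F\|_{Y_s}$ uniformly in $\zeta$.*

Let $R_j(\zeta)$ be the resolvent of $i(\partial_r^2-2j/r^2)$. Its two channels have the kernels (2.7), up to factors $\mp i$, with $k^2=\pm i\zeta$. These kernels extend continuously to $\operatorname{Re}\zeta=0$. The proof of the theorem rests on the following lemma.

**Lemma IV.2.** *If $\operatorname{Re}\zeta\ge0$, $z\in X_s$ and $z=R_0(\zeta)\mathcal V^\sharp z$, then $z=0$.*

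*Proof.* By (3.3), $r\mathcal V^\sharp z\in L^1$. So $z$ is bounded and, when $\zeta\ne0$, outgoing at infinity. Applying $\beta$ to $\zeta z=\mathcal G^\sharp z$ gives $(\zeta+\kappa)\beta(z)=0$. Hence $\beta(z)=0$. By (4.1), $\psi=Bz$ satisfies $\psi(0)=0$ and
$$\zeta\psi=\mathcal L\psi-Z$$
for some $Z$ in the complexified span of $iw$ and $\tilde w$. It suffices to show that $\psi$ lies in this span, because $\ell(\psi)=0$ then forces $\psi=0$.

If $\zeta=0$, note that $\psi=O(r)$. A nonzero $Z$ has a nonzero limit at infinity and would make $\psi$ grow quadratically. Thus $Z=0$ and $\mathcal L\psi=0$.

If $\zeta\ne0$, the function $(\psi_1,\psi_2)=\psi+Z/\zeta$ solves
$$L_-\psi_2=\zeta\psi_1,\qquad L_+\psi_1=-\zeta\psi_2 .$$
By Levinson's theorem [4, Ch. 3], this system has a basis of solutions asymptotic to the free exponentials. Since $A(\psi+Z/\zeta)=z+o(1)$, only decaying or outgoing ones occur.

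Suppose $\operatorname{Re}\zeta>0$ and $(\psi_1,\psi_2)\ne0$. Then we have an eigenfunction, with
$$0<\langle L_-\psi_2,\psi_2\rangle=\zeta\langle\psi_1,\psi_2\rangle,\qquad\langle L_+\psi_1,\psi_1\rangle=-\zeta\langle\psi_2,\psi_1\rangle .$$
So $\zeta^2$ is real, $\zeta=\kappa$, and the eigenfunction is a multiple of $e_+$. This contradicts $\beta(z)=0$.

Suppose $\zeta$ is imaginary. Multiplying $\psi_2$ by $\pm i$ gives the real symmetric system of Appendix A, with $\mu=|\zeta|$. Its flux $\operatorname{Im}(\bar\psi_1\psi_1'+\bar\psi_2\psi_2')$ is constant and vanishes at $0$. The outgoing amplitude is therefore zero, and Lemma A.1 gives $\psi_1=\psi_2=0$. ∎

*Proof of Theorem IV.1.* Write $\mathcal V^\sharp=-2i/r^2+\mathcal V_1$. Since $U-2/r^2$ is bounded, Lemma II.1 gives $\|\langle r\rangle^2\mathcal V_1z\|_{X_s}\lesssim\|z\|_{X_s}$.

For $\operatorname{Re}\zeta>0$, the two free homogeneous equations have no nonzero solution in $X_s$. Our equation is therefore equivalent to each of
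$$z=R_0(\mathcal V^\sharp z+F),\qquad z=R_1(\mathcal V_1z+F).$$
For small $\eta>0$, use $|G_1|\lesssim|k|^{-\eta}\min(r,r')^{1-\eta}$ and $\langle r'\rangle^{-2}\le r'^{\,\eta-2}$. Schur's test gives $\|R_1\mathcal V_1\|_{X_s\to X_s}\lesssim|k|^{-\eta}$, which settles large $|\zeta|$.

Suppose the a priori bound fails for bounded $\zeta$. Take $\zeta_n\to\zeta$, $\|z_n\|_{X_s}=1$, $F_n\to0$ and $z_n\rightharpoonup z$. By dominated convergence in (2.7), $z=R_0(\zeta)\mathcal V^\sharp z$, so $z=0$. The equation then gives $z_n\to0$ in $H^1_{\rm loc}(0,\infty)$.

Let $\chi$ be a cutoff equal to $1$ near $0$. Then
$$\chi z_n=R_1(\zeta_n)\big(\chi\mathcal V_1z_n+\chi F_n-i[\partial_r^2,\chi]z_n\big).$$
The source tends to zero in $Y_s$, because $\|1_{r<\varrho}\mathcal V_1z_n\|_{Y_s}\lesssim\varrho^2$. Thus $\chi z_n\to0$ in $X_s$. The decaying weight in (3.3) now gives $\mathcal V^\sharp z_n\to0$ in $Y_s$. Hence $z_n\to0$ in $X_s$, a contradiction.

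So $1-R_0(\zeta)\mathcal V^\sharp$ is uniformly bounded below, and it is invertible for large $\zeta$. By connectedness it is invertible in the whole half-plane. ∎

The inverse is bounded and holomorphic in $\zeta$, so its Laplace multiplier is causal. Consequently, let $q$ be constant and suppose that $z=f+\Gamma(1_I\mathcal V_q^\sharp z)$ on an interval $I$, with $z,f\in L^2(I;X_s)$. Then
$$\|z-f\|_{L^2(I;X_s)}\lesssim\|\mathcal V^\sharp_qf\|_{L^2(I;Y_s)}\lesssim\|\langle r/\lambda\rangle^{-1}f\|_{L^2(I;X_s)},\tag{4.2}$$
uniformly in $q$ and $I$.

### B. Slowly varying scale

**Proposition IV.3.** *Let $\delta$ be sufficiently small. Let $q\in C^1([0,T);\mathbb C\setminus\{0\})$ satisfy $\lambda^2|\dot q|\le\delta|q|$ and $\lambda(0)^2\le\delta$. Suppose that $z\in C([0,T);H^1_0)\cap L^2_{\rm loc}([0,T);X_s)$ solves*
$$z_t=iz_{rr}+\mathcal V_qz+F,\qquad\|F\|_{Y_s}\le\delta\|z\|_{X_s}+e(t).$$
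*Put*
$$\tau=\int_0^t\lambda^{-2},\qquad\mathfrak b=(1+t)^\alpha\lambda^{-s}\beta_q(z),\qquad e_*=\|(1+t)^\alpha e\|_{L^2},\qquad D=\|z(0)\|_{[s]}+e_* .$$
*Then, on every interval $[0,T']\subset[0,T)$,*
$$\|z\|_{\mathbf X_s\cap L^\infty\dot H^s}\lesssim D+|\mathfrak b(T')|.\tag{4.3}$$
*If moreover $\tau(T)=\infty$ and $\|z(t)\|$ is bounded, then on $[0,T)$*
$$\|z\|_{\mathbf X_s\cap L^\infty\dot H^s}\lesssim D,\qquad|\mathfrak b(0)|\lesssim\delta D+e_* .\tag{4.4}$$

*Proof.* The hypotheses give $\lambda^2\lesssim\delta(1+t)$. So both $\log q$ and $\log(1+t)$ have $\tau$-derivative $O(\delta)$. We fix a large integer $K$ and take $K\delta\ll1$.

*Step 1. If $z=f+\Gamma\mathcal V_q^\sharp z$ on $[0,T']$, then $\|z\|_{\mathbf X_s}\lesssim\|f\|_{\mathbf X_s}$.*

Let $x(t)=(1+t)^\alpha\|\langle r/\lambda\rangle^{-1}z\|_{X_s}$, and define $x_f$ in the same way from $f$. Use the bound $rr'(t-t')^{-3/2}$ for the Dirichlet kernel, together with (3.3) and Cauchy–Schwarz. It shows that the sources at times $t'$ with $\tau(t)-\tau(t')\ge j$ contribute at most $Ck_jx$ to $x$, where $k_j$ has the kernel
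$$k_j(t,t')=\Big(\frac{1+t}{1+t'}\Big)^\alpha\frac{\lambda(t)^{1/2-s}\lambda(t')^{1/2+s}}{(t-t')^{3/2}}\,1_{\tau(t)-\tau(t')\ge j}.$$

For $1\le j\le K$ we have $\|k_j\|_{L^2\to L^2}\lesssim j^{-1/2}$. Indeed, $t-t'\gtrsim j\max(\lambda(t)^2,\lambda(t')^2)$ on the support. Where $1+t\le2(1+t')$, both Schur integrals are therefore $O(j^{-1/2})$. Elsewhere, $k_j\lesssim\delta^{1/2}(1+t)^{\alpha-1}(1+t')^{-\alpha}$, which is a Hardy kernel because $\alpha<1/2$.

For $n\in\mathbb Z$, let $I_n=\{n\le\tau<n+1\}\cap[0,T']$. On the window $I=I_n\cup\dots\cup I_{n+K-1}$, freeze $q$ at its first value and apply (4.2). There are three additional terms:

- Unfreezing $q$ costs $CK\delta\|x\|_{L^2(I)}$, by (3.3) and Lemma II.2. This is absorbed.
- The sources in $I_{n-1}$ cost $C\|x\|_{L^2(I_{n-1})}$, by Lemma II.2.
- The earlier sources cost $Ck_{j+1}x$ on $I_{n+j}$.

Thus, with a constant independent of $K$,
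$$\|x\|^2_{L^2(I)}\lesssim\|x_f\|_{L^2(I)}^2+\|x\|^2_{L^2(I_{n-1})}+\sum_{j=0}^{K-1}\|k_{j+1}x\|^2_{L^2(I_{n+j})}.$$
Summing over $n$ gives
$$K\|x\|_{L^2}^2\lesssim K\|x_f\|_{L^2}^2+(1+\log K)\|x\|_{L^2}^2 .$$
For large $K$ we get $\|x\|_{L^2}\lesssim\|x_f\|_{L^2}$. Lemma II.2 and (3.3) complete the step.

*Step 2. The unstable mode.* The term $(\mathcal V_q-\mathcal V^\sharp_q)z=2\kappa\lambda^{-2}\beta_q(z)S_q\mathsf e$ has $\mathbf Y_s$ norm $C\|\mathfrak b\|_{L^2(d\tau)}$. Step 1 and Lemma II.2 give
$$\|z\|_{\mathbf X_s\cap L^\infty\dot H^s}\lesssim D+\|\mathfrak b\|_{L^2(d\tau)}.$$
Since $\beta\circ\mathcal G=\kappa\beta$,
$$\frac{d\mathfrak b}{d\tau}=(\kappa+O(\delta))\mathfrak b+O\big(\lambda(1+t)^\alpha(\delta\|z\|_{X_s}+e)\big).$$
Multiplying by $\mathfrak b$ and integrating,
$$\mathfrak b(0)^2+\int_0^{\tau(T')}\mathfrak b^2d\tau\lesssim\mathfrak b(T')^2+\delta^2\|z\|^2_{\mathbf X_s}+e_*^2 .\tag{4.5}$$
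These two estimates prove (4.3).

*Step 3. The terminal term.* We have shown that $N(\tau)=\int_0^\tau\mathfrak b^2$ satisfies $N\le C(D^2+N')$. If $N$ ever exceeded $2CD^2$, it would grow at least like $e^{\tau/2C}$. But the boundedness of $\|z\|$ gives $|\mathfrak b|\lesssim e^{C'\delta\tau}$, so this is impossible for small $\delta$. Hence $N$ is bounded, and $\mathfrak b(T')\to0$ along a sequence $T'\to T$. Now (4.3) and (4.5) give (4.4). ∎

## V. TIME DECAY OF TRAPPED SOLUTIONS

A trapped solution has $\tau(T)=\infty$. Otherwise (3.1) would keep $\lambda$ bounded above and below, $T$ would be finite, and the solution would extend. Also, $\lambda^2$ is Lipschitz in $t$ by (3.1). Consequently, **if $T<\infty$, then $q(t)\to0$ as $t\to T$.**

### A. The equation for the charge

The function $y=v+\int_r^\infty(1-w_\lambda^2)u$ belongs to $C_tH^2\cap C_t^1L^2$ on the half-line. By (3.2), it solves the Neumann problem
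$$y_t=iy_{rr}-\int_r^\infty\mathcal F,\qquad y_r(t,0)=0 .$$
Duhamel's formula gives
$$y(t,r)=-\int M_t(r,r')z(0,r')\,dr'-\int_0^t\!\!\int M_{t-t'}(r,r')\mathcal F(t',r')\,dr'dt',\tag{5.1}$$
where $M_t(r,r')=(4\pi it)^{-1/2}\int_{r-r'}^{r+r'}e^{i\xi^2/4t}d\xi$. This kernel satisfies
$$|M_t|\lesssim\min(1,r't^{-1/2}),\qquad|\partial_tM_t(0,r')|\lesssim r't^{-3/2},\qquad\sqrt t\,M_t(0,r')\to\frac{r'}{\sqrt{\pi i}}\ \ (t\to\infty).$$
By Cauchy–Schwarz,
$$\int|M_t||F|\,dr'\lesssim t^{s/2-1/4}\|F\|_{Y_s},\qquad|s|<\tfrac12 .\tag{5.2}$$
The first term of (5.1) is $O((1+t)^{-1/2}\|\langle r\rangle z(0)\|_{L^1})$. We denote its value at $r=0$ by $h[z(0)](t)$. The second term, with source $F$, is denoted by $y_F$.

**Lemma V.1.** *Let $\Lambda(t)=\mu^2/(1+t)$ with $\mu\le1$, and let $N=\|\langle r/\Lambda\rangle^{1/2}F\|_{\mathbf Y_{\sigma'}}<\infty$. Then $|y_F|\lesssim\mu^{2/3}N(1+t)^{-1/2}$. If $T=\infty$, then $\sqrt t\,y_F(t,0)$ converges.*

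*Proof.* Let $G(t)$ be the function whose $L^2$ norm is $N$. With $s_0=-7/15$,
$$\|rF\|_{L^1}\lesssim\Lambda^{2/5}(1+t)^{-1/6}G,\qquad\|F\|_{Y_{s_0}}\lesssim\Lambda^{11/30}(1+t)^{-1/6}G .$$
The first quantity has time integral $O(\mu^{4/5}N)$, because $\frac25+\frac16>\frac12$. For $t\ge1$ this controls the contribution of $t'\le t/2$. It also gives the limit of that contribution, by dominated convergence.

By (5.2) and the second bound, the times $t'\in[t/2,t]$ contribute at most
$$C\mu^{11/15}N\,t^{\frac1{60}-\frac{11}{30}-\frac16}=C\mu^{11/15}N\,t^{-31/60}.$$
For $t\le1$, use (5.2) on the whole interval. ∎

**Theorem V.2.** *Let $u$ be trapped, with $u(0)\in\Sigma$ and $\|z(0)\|_{[\sigma]}\lesssim\varepsilon$. Then*
$$\|z\|_{\mathbf X_s\cap L^\infty\dot H^s}\lesssim\varepsilon\qquad(s=\sigma',0,\sigma),\tag{5.3}$$
$$m(z(t))\lesssim\varepsilon(1+t)^{-1/2},\qquad|p(t)-h[z(0)](t)|\lesssim\varepsilon^{5/3}(1+t)^{-1/2}.\tag{5.4}$$
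*If $T=\infty$, then (1.2) holds, except that $c$ may vanish.*

*Proof.* By (3.1) and (3.4), Proposition IV.3 applies with $e=0$ and $\delta\simeq\delta_0$. This gives (5.3).

Suppose that $m(z(t))\le C_1\varepsilon(1+t)^{-1/2}$ up to some time. By (2.6), Lemma III.1 applies with $\Lambda=(CC_1\varepsilon)^2/(1+t)$. It gives $\|\langle r/\Lambda\rangle^{1/2}\mathcal F\|_{\mathbf Y_{\sigma'}}\lesssim\varepsilon$. Then (5.1) and Lemma V.1 yield
$$(1+t)^{1/2}m(z(t))\le C\varepsilon+C(C_1\varepsilon)^{2/3}\varepsilon .$$
A continuity argument proves (5.4).

Let $T=\infty$. Then $\sqrt t\,p(t)$ converges, and $q/p\to1$ by (2.6). Since $\mathcal F\in\mathbf Y_0$, Lemma II.2 gives $z(t)=e^{it\partial^2}z_\infty+o(1)$ in $L^2$. By (2.3), the same holds for $\partial_r(r\varphi)$.

As $t\to+\infty$, a Dirichlet wave is asymptotic on $r>0$ to a Neumann wave. Namely, take the even function whose Fourier transform agrees, at positive frequencies, with that of the odd extension of $z_\infty$. Every $L^2$ Neumann wave equals $\partial_r(re^{it\Delta}u_+)$ for some radial $u_+\in\dot H^1$. ∎

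### B. Differences of trapped solutions

**Theorem V.3.** *Let $u,\tilde u$ be as in Theorem V.2, with lifespans $T\le\tilde T$. Put $f=z-\tilde z$ and $d=\|f(0)\|_{[\sigma']}$. On $[0,T)$,*
$$(1+t)^{1/2}m(f(t))+\|f(t)\|_{\dot H^{\sigma'}}\lesssim d,\tag{5.5}$$
$$|p-\tilde p-h[f(0)]|\lesssim\varepsilon^{2/3}d\,(1+t)^{-1/2}.\tag{5.6}$$
*Moreover,*
$$\lambda(0)^{-\sigma'}|\beta_{q(0)}(f(0))|\lesssim\varepsilon d .\tag{5.7}$$

*Proof.* Let $m_*=\sup_{t<T}m(f(t))$, which is finite by (5.4). By (3.5), (2.6) and (5.3), $f$ satisfies the hypotheses of Proposition IV.3. Here we use the charge $q$ of $u$, with $s=\sigma'$, $\delta\simeq\varepsilon$ and $e_*\lesssim\varepsilon m_*$. Hence
$$\|f\|_{\mathbf X_{\sigma'}\cap L^\infty\dot H^{\sigma'}}\lesssim d+\varepsilon m_* .$$
Take $\Lambda=C\varepsilon^2/(1+t)$. By (3.3) and (3.5), the quantity $N$ of Lemma V.1 for $\mathcal F(q,z)-\mathcal F(\tilde q,\tilde z)$ is $O(d+\varepsilon m_*)$. So (5.1) gives
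$$(1+t)^{1/2}m(f(t))\lesssim d+\varepsilon^{2/3}(d+\varepsilon m_*).$$
Therefore $m_*\lesssim d$, and (5.5) and (5.6) follow. The second part of (4.4) gives (5.7). ∎

### C. The charge near a blow-up time

**Lemma V.4.** *In Theorem V.2, suppose $T<\infty$. Then $|p(t)|\le C(T-t)^{2/3}$ for $T/2\le t<T$. The constant is uniform for $T$ in compact subsets of $(0,\infty)$.*

*Proof.* Let $g=\|z\|_{X_\sigma}$, so that $\|g\|_{L^2}\lesssim1$. By (3.1), $|\dot q|\lesssim|q|^{2\sigma-1}g$. Integrating back from $T$ gives $\lambda(t)\lesssim(T-t)^{5/6}$.

By (3.3), (3.7) and Young's inequality, we can write $\mathcal F=F_1+F_2$, where
$$\|\langle r/\lambda\rangle F_1\|_{Y_\sigma}\lesssim g,\qquad|F_2|\lesssim|\varphi|^4\mathsf z .$$
We have $|\varphi|\lesssim\min(r^{\sigma-1/2},r^{-1})$ and $\|r^{-\sigma}\mathsf z\|\lesssim1$. Hence $\|\langle r\rangle F_2\|_{L^1}\lesssim1$.

Put $\Delta=T-t$; we may assume $\Delta\le1$. Subtract (5.1) at $r=0$ and time $t$ from the same formula at a time tending to $T$, where $p\to0$. The free term contributes $O(\Delta)$. The term $F_2$ contributes at most
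$$C\int_0^\infty\min(1,\Delta\xi^{-3/2})\,d\xi\lesssim\Delta^{2/3}.$$

For $F_1$ and $T-t'\le2\Delta$, use (5.2) with $\|F_1\|_{Y_{-2/5}}\lesssim\lambda^{4/5}g$. This gives $O(\Delta^{1/20+2/3})$.

For earlier $t'$, use $\|rF_1\|_{L^1}\lesssim\lambda^{9/10}g$ and the bound on $\partial_tM$. This gives
$$C\Delta\int_{T-t'>2\Delta}(T-t')^{-3/4}g(t')\,dt'\lesssim\Delta^{3/4}.\qquad∎$$

## VI. THE THRESHOLD MANIFOLD AND ITS GENERIC POINT

**Proposition VI.1.** *Let $u_0\in\mathcal O_\varepsilon$ have coordinates $(q,z_0)$. There is exactly one real number $a=a(u_0)$ for which $u_0+a\mathcal Y_q$ is trapped with initial charge $q$. It satisfies $|a|\lesssim\varepsilon\lambda^\sigma$. For two data with $|q/\tilde q-1|$ small,*
$$\lambda^{-\sigma'}|a-\tilde a|\lesssim\lambda^{-\sigma'}|\beta_q(z_0-\tilde z_0)|+\varepsilon\|z_0-\tilde z_0\|_{[\sigma']},\tag{6.1}$$
*where the untilded datum is the one whose trapped solution has the shorter lifespan.*

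*Proof. Existence.* Take $\varepsilon\ll\delta_1\ll\delta_0$, and put $b(t)=\beta_{q(t)}(z(t))$. Let $a$ range over the interval on which $|b(0)|\le\delta_1$. As long as $|b|\le\delta_1$, estimate (4.3) with $s=0$ gives $\|z\|\lesssim\delta_1$, so the solution stays in $\mathcal T$. During this time, (3.1) and (3.7) give
$$\frac{db}{d\tau}=\kappa b+O(\delta_1^2).$$
Exits through $b=\pm\delta_1$ are therefore transversal. The two sets of exiting parameters are open, disjoint and nonempty, so they cannot cover the interval. Any remaining $a$ gives a trapped solution.

*Size.* Since $\lambda\lesssim1$, we have $\|S_q\mathsf e\|_{[s]}\simeq\lambda^{-s}$ for $s=\sigma,\sigma'$. For any trapped choice of $a$, (4.4) with $s=\sigma$ gives
$$\lambda^{-\sigma}|\beta_q(z_0)+a|\lesssim\delta_0(\varepsilon+\lambda^{-\sigma}|a|).$$
Thus $|a|\lesssim\varepsilon\lambda^\sigma$, and Section V applies to the corrected datum.

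*Lipschitz bound and uniqueness.* The corrected data differ by
$$f(0)=(z_0-\tilde z_0)+(a-\tilde a)S_q\mathsf e+\tilde a(S_q-S_{\tilde q})\mathsf e .\tag{6.2}$$
By (2.6), the last term has $[\sigma']$ norm at most
$$C\varepsilon\lambda^{1/2}|q-\tilde q|/|q|\lesssim\varepsilon\|z_0-\tilde z_0\|_{[\sigma']}.$$
Inserting (6.2) in (5.7) and absorbing gives (6.1). Taking $z_0=\tilde z_0$ gives uniqueness. ∎

Let $z_1,z_2\in C_c^\infty((0,\infty))$ approximate $\partial_re^{-r^2}$ and $\partial_re^{-r^2/4}$ in the norm $\|\langle r\rangle\cdot\|_{L^1}$. They are fixed before $\varepsilon$. Up to errors that are as small a multiple of $(1+t)^{-1/2}$ as we wish,
$$h[z_1]=(1+4it)^{-1/2},\qquad h[z_2]=(1+it)^{-1/2}.\tag{6.3}$$
Given a datum in $\mathcal O_\varepsilon$ with coordinate $z_0$, and a small $\eta\in\mathbb C$, take the datum with coordinate $z_0+\eta z_1$. Correct it by Proposition VI.1, and call the resulting trapped solution $u^\eta$.

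**Lemma VI.2.** *The set of $\eta$ for which $u^\eta$ blows up in finite time, or is global with $c=0$, has Hausdorff dimension at most $3/2$.*

*Proof.* We have $\lambda^{-\sigma'}|\beta_q(z_1)|\lesssim\lambda^{1/2}\lesssim\varepsilon$. So (6.1) and (6.2) give
$$\|z^\eta(0)-z^{\eta'}(0)-(\eta-\eta')z_1\|_{[\sigma']}\lesssim\varepsilon|\eta-\eta'|.\tag{6.4}$$
By (5.6) and (6.3), on the common lifespan,
$$|p^\eta(t)-p^{\eta'}(t)|\gtrsim|\eta-\eta'|(1+t)^{-1/2}.\tag{6.5}$$
Hence at most one global solution of the family has $c=0$.

Suppose that two solutions blow up, at times $T_\eta\le T_{\eta'}$ in a given interval $[T_0,2T_0]$. Let $t\to T_\eta$ in (6.5) and use Lemma V.4. We obtain
$$|\eta-\eta'|\le C(T_0)|T_\eta-T_{\eta'}|^{2/3}.$$
These parameters thus form a $\frac23$-Hölder image of a subset of $\mathbb R$, which has dimension at most $3/2$. Countably many such intervals cover $(0,\infty)$. ∎

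*Proof of Theorem 1.* We have $\mathcal M=\{u_0\in\mathcal O_\varepsilon:a(u_0)=0\}$. The function $a$ is locally Lipschitz and satisfies $a(u_0+\xi\mathcal Y_q)=a(u_0)-\xi$. So $\mathcal M$ is locally a Lipschitz graph in the direction $\mathcal Y_q$. It is nonempty, because it contains the corrections of all data in $\mathcal O_{\varepsilon/C}$.

By Theorem V.2, a point of $\mathcal M$ lies in $\mathcal M_*$ exactly when $\inf_{t<T}(1+t)^{1/2}|p(t)|>0$. This condition is open, by (5.5) and the fact that $p\to0$ at a finite endpoint. Finally, apply Lemma VI.2 at a point of $\mathcal M$. By (6.4), the map $\eta\mapsto u^\eta(0)$ parametrizes the required disc. This also proves density. ∎

## VII. CONTINUATION AND ROTATIONAL INSTABILITY

*Proof of Theorem 2.* By Theorem 1 there are global solutions $u^n$ with data in $\mathcal M$ tending to $u_0$. Consider any such sequence. By (5.5) and (2.6), the functions $(1+t)^{1/2}q^n$ and $(1+t)^{1/2}y^n$ converge uniformly, and $z^n$ converges in $L^\infty_t\dot H^{\sigma'}$. The limits do not depend on the sequence, and they satisfy (1.3). On $[0,T)$ they are the coordinates of the maximal solution. Interpolation with (5.3) gives $z^n\to z$ in $L^\infty_tL^2$.

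Define $v=ru$ by the last expression in (2.4), with $w_0=1$. The functions $v^n$ are uniformly bounded, and they converge to $v$ uniformly on $r\ge\varrho$ for each $\varrho>0$. Their tails are controlled by
$$\|xu^n(t)\|_{L^2}\le\|xu^n(0)\|_{L^2}+2t\sup\|\nabla u^n\|_{L^2}.$$
Hence $u^n\to u$ in $L^2$, locally uniformly in time. The nonlinear terms are bounded in $L^{6/5}$ and converge almost everywhere. This proves (a).

Outside $\mathcal S$, formula (2.1) gives locally uniform convergence in $\dot H^1$. By continuous dependence, $u$ is a strong solution there, with energy $E(u_0)$.

If $t\in\mathcal S$, then (2.3) shows that $\varphi^n(t)\to u(t)$ in $\dot H^1$, while $Q_{q^n(t)}\rightharpoonup0$. The energy decouples, so $E(u_0)=E(W)+E(u(t))$.

Suppose finally that $\mathcal S$ contains an open interval $I$. On $I$ we have $v=\int_0^rz$. Bound (5.3) passes to the limit and gives $r^{-1-\sigma}v_r\in L^2(I\times\mathbb R_+)$ and $|u|^4\lesssim r^{-2/5}$. Lemma B.1 then yields $u=0$ on $I$, which contradicts mass conservation. ∎

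The estimates (5.4) pass to the continuations. So does the existence of $c=\lim\sqrt t\,q(t)$, which depends continuously on the datum by (1.3).

*Proof of Theorem 3.* The curve
$$\gamma(t)=\Big(\frac{1+4it}{1+it}\Big)^{1/2},\qquad0\le t\le\infty,$$
is a smooth simple arc from $1$ to $2$. Let $\mathcal D$ be a small disc around $\gamma(1)$, away from the endpoints, which the arc cuts in two. Pick $\eta_+,\eta_-\in\mathcal D$ on opposite sides of the arc.

For $\eta\in\mathcal D$ and $\varepsilon'\ll\varepsilon$, take the datum with coordinate $\varepsilon'(\eta z_1-z_2)$ and correct it by Proposition VI.1. By (2.4), the result is a Schwartz function, and it belongs to $\mathcal M$. Let $q^\eta$ be the charge of its continuation.

The correction changes $h$ by $O(\varepsilon'\lambda(0)^{\sigma+1/2}(1+t)^{-1/2})$. Hence (5.4), (2.6) and (6.3) show that
$$\sup_{\eta\in\mathcal D,\ t\ge0}\Big|\frac{(1+4it)^{1/2}q^\eta(t)}{\varepsilon'}-(\eta-\gamma(t))\Big|\tag{7.1}$$
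can be made as small as we wish. In particular, $q^\eta(0)$ and $c^\eta$ do not vanish on $\mathcal D$, and $\eta_\pm$ give data in $\mathcal M_*$.

Let $\mathcal D_*$ be the set of parameters giving data in $\mathcal M_*$. It is open, and it is dense by Lemma VI.2. For $\eta\in\mathcal D_*$, let $\Theta(\eta)$ be the total increment of $\arg q^\eta$. Since $c^\eta/q^\eta(0)$ is continuous and nonzero on $\mathcal D$, it has a continuous argument $\Theta_0$ there. Thus
$$\Theta=\Theta_0+2\pi N,$$
where $N$ is integer valued and, by (1.3), locally constant on $\mathcal D_*$.

The increment of $\arg(\eta-\gamma(t))$ jumps by $\pm2\pi$ when $\eta$ crosses the arc. Hence (7.1) gives $N(\eta_+)\ne N(\eta_-)$.

If every point of $\mathcal D$ had a neighbourhood on which $N$ takes a single value, then $N$ would extend to a locally constant function on $\mathcal D$. This is impossible. So there is $\eta_*$ such that $N$ takes at least two values in each neighbourhood of $\eta_*$. This supplies the two sequences.

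Clearly $\eta_*\notin\mathcal D_*$. Since $c^{\eta_*}\ne0$, the corresponding solution blows up in finite time and its singular set is compact. ∎

## Appendix A: Absence of embedded eigenvalues

The next statement is the radial three-dimensional case of a theorem of T. Kim [17]. We include a short direct proof.

**Lemma A.1.** *Let $\mu>0$. The system*
$$\psi_1''+5P\psi_1=\mu\psi_2,\qquad\psi_2''+P\psi_2=\mu\psi_1$$
*has no nonzero solution that vanishes at $0$ and tends to zero at infinity.*

*Proof.* By Levinson's theorem, the decaying solutions are multiples of one real solution with $\psi_1,\psi_2\sim e^{-\sqrt\mu\,r}$. Put $r=\cot(x/2)$ and $\psi_j=f_j(x)/\sin(x/2)$, for $0<x\le\pi$. Then
$$f_1''+4f_1=\nu f_2,\qquad f_2''+f_2=\nu f_1,\qquad\nu(x)=\frac\mu{4\sin^4(x/2)} .$$
The functions $f_j$ are positive near $0$, and they vanish there to infinite order together with their derivatives. Hence
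$$f_2(x)=\int_0^xK(x,x')\nu(x')f_2(x')\,dx',\qquad K=\frac12\int_{x'}^x\sin(x-\xi)\,\nu(\xi)\sin2(\xi-x')\,d\xi .$$

Let $L=x-x'\in(0,\pi)$. If $L\le\pi/2$, then clearly $K>0$. Otherwise, $\sin2(\xi-x')$ changes sign once, from positive to negative, and $\nu$ is decreasing. Therefore
$$K\ge\frac{\nu(x'+\frac\pi2)}2\int_0^L\sin(L-\xi)\sin2\xi\,d\xi=\frac{\nu(x'+\frac\pi2)}3\sin L\,(1-\cos L)>0 .$$
So $f_2$ has no first zero in $(0,\pi]$, and $\psi_2(0)=f_2(\pi)>0$. ∎

## Appendix B: Unique continuation from the origin

We use a Carleman weight of the type considered in [12].

**Lemma B.1.** *Let $I$ be an open interval, and let $v\in C(I;L^2(\mathbb R_+))$ satisfy*
$$v(t,0)=0,\qquad r^{-1-\sigma}v_r\in L^2(I\times\mathbb R_+),\qquad|iv_t+v_{rr}|\lesssim r^{-2/5}|v| .$$
*Then $v=0$.*

*Proof.* By Hardy's inequality, $r^{-2-\sigma}v\in L^2$. The extension of $v$ by zero to $r<0$ therefore satisfies the same differential inequality, with no boundary terms.

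Fix $t_0\in I$ and $r_0>0$. Let $\chi$ be a product cutoff supported in $I\times\{|r|\le3r_0/4\}$, equal to $1$ for $|t-t_0|\le\varrho$ and $|r|\le r_0/2$. Put
$$\Phi=(r_0-r)^2-\frac{r_0^2}{\varrho^2}(t-t_0)^2,\qquad f=e^{\gamma\Phi}\chi v .$$
The conjugate of $i\partial_t+\partial_r^2$ by $e^{\gamma\Phi}$ has symmetric part $i\partial_t+\partial_r^2+\gamma^2\Phi_r^2$. Its antisymmetric part is $-2\gamma\Phi_r\partial_r-\gamma\Phi_{rr}-i\gamma\Phi_t$. Computing their commutator, after mollification, gives
$$\|e^{\gamma\Phi}(i\partial_t+\partial_r^2)(\chi v)\|_{L^2}^2\ge8\gamma\|f_r\|_{L^2}^2+\iint\Big(32\gamma^3(r_0-r)^2-\frac{2\gamma r_0^2}{\varrho^2}\Big)|f|^2 .$$

For large $\gamma$, the term $r^{-2/5}f$ is absorbed by Hardy's inequality. Where $r\ge0$ and $\chi$ is not locally constant, we have $\Phi\le r_0^2/4$. Hence $\|f\|_{L^2}\lesssim e^{\gamma r_0^2/4}$.

Letting $\gamma\to\infty$ shows that $\chi v=0$ on $\{\Phi>r_0^2/4\}$. By continuity in time, $v(t_0,r)=0$ for $r<r_0/2$. Both $t_0$ and $r_0$ were arbitrary. ∎
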